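\documentclass[11pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks, linkcolor=blue, citecolor=magenta]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{con}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\DeclareMathOperator{\Index}{index}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Ideals with large index and superpolynomial regularity]{Ideals with large index and superpolynomial regularity, and their powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green--Lazarsfeld index of an ideal generated by quadrics counts the linear steps at the beginning of its minimal free resolution. An edge ideal of index at least $2$ has regularity at most logarithmic in the number $N$ of variables. Constantinescu, Kahle and Varbaro asked whether the regularity of arbitrary quadratic ideals of index at least $2$ can grow linearly in $N$. We show that it can grow faster than any polynomial, even for prime ideals and for arbitrarily large index: for every $p\geq 2$ and over every field, there are quadratic prime ideals of index at least $p$ and regularity at least $2^{\gamma N^{1/(p+3)}}$, where $\gamma>0$ depends only on $p$. We also construct quadratic ideals of arbitrarily large index none of whose higher powers is linearly presented. Finally, we disprove a conjecture of Eisenbud, Huneke and Ulrich on the number of linear steps in the resolutions of powers of an $\mm$-primary ideal.
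\end{abstract}

\maketitle

\section*{Introduction}

This paper is about how much the linear steps at the beginning of a free resolution can say about the rest of it. Let $S$ be a standard graded polynomial ring in $N$ variables over a field $\K$, with graded maximal ideal $\mm$. For a finitely generated graded $S$-module $M$, let $t_i(M)$ be the largest $j$ with $\beta_{i,j}(M)\neq0$. The \emph{Green--Lazarsfeld index} of an ideal $I\subset S$ generated in a single degree $d$ is
\[
\Index(I)=\inf\{i:\ t_i(I)>i+d\}.
\]
Thus $\Index(I)\geq 2$ means that $I$ is linearly presented. For $d=2$, the inequality $\Index(I)\geq p$ is the property $N_{2,p}$ of \cite{EGHP}.

For edge ideals the index has a strong influence on the whole resolution. It can be read from the shortest induced cycle of length at least $4$ in the complementary graph \cite{Fr, EGHP}. The graphs for which it equals the projective dimension, or is one less, are classified in \cite{BHZ} and \cite{Bi}. Dao, Huneke and Schweig \cite{DHS} proved that an edge ideal of index at least $2$ has regularity $O(\log N)$, and by \cite{CKV2} no constant bound exists, however large the index is. For ideals defining Koszul algebras the regularity is at most linear in $N$, and the bound improves as the index grows \cite{ACI}. On the other hand, without any assumption on the index, the regularity of quadratic ideals can be doubly exponential in $N$; see \cite{MM, BM, Mc}. These examples have syzygies of very large degree already at the first step.

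It is therefore natural to ask what the index does for an arbitrary ideal generated by quadrics. Constantinescu, Kahle and Varbaro \cite{CKV1} asked whether there is a family of linearly presented quadratic ideals whose regularity is at least a positive multiple of $N$; see also the survey \cite{Mc}. To the best of our knowledge, the fastest growth known so far has order $\sqrt N$, and is attained by Veronese rings. Our main result answers the question affirmatively, and shows that there is no polynomial bound at all.

\begin{thm}\label{main}
Let $p\geq 2$. There is a constant $\gamma>0$, depending only on $p$, with the following property. For every field $\K$ and every sufficiently large $N$, there is a prime ideal $P\subset\K[x_1,\ldots,x_N]$ generated by quadrics such that
\[
\Index(P)\geq p\qquad\text{and}\qquad \reg(P)\geq 2^{\gamma N^{1/(p+3)}}.
\]
\end{thm}

We prove this in Section~\ref{regularity}. The main step is Theorem~\ref{machine}. For fixed $q$, it gives quadratic algebras whose shifts satisfy $t_i\leq 2i$ for all $i\leq q$, as for a Koszul algebra, while $t_{2q+1}$ is exponential in the number of variables. They are obtained by iterating one exact functor. The substitution $x_i\mapsto x_i^2$ doubles the shifts of a module. A truncation then makes the first steps of the resolution linear again, but it only subtracts a constant from the later shifts. Repeating these two operations directly would produce exponentially many generators. We avoid this by recording each truncation in a new set of variables.

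Some of the ingredients are known. The truncation principle is from \cite{EHU}, and truncated complete intersections serve as extremal examples in \cite{DE}. Encoding a large exponent by a few low-degree relations in auxiliary variables goes back to Mayr and Meyer \cite{MM}. To pass to prime ideals we use a variant of the Rees-like algebra of McCullough and Peeva \cite{MP}, together with Green's theorem on Veronese embeddings \cite{Gr, BCR}.

Section~\ref{powers} deals with powers. If $I$ is an edge ideal with $\Index(I)\geq2$, then all powers of $I$ are linearly presented \cite{BHZ}. Moreover, its high powers have a linear resolution. This was conjectured by Nevo and Peeva \cite{NP} and recently proved by Dupont Garc\'ia \cite{Du} and H\`a \cite{Ha}; see \cite{DM} for an exact formula for the regularity of the powers. In Theorem~\ref{quadratic powers} we show that neither statement extends to quadratic ideals, whatever their index: every power $I^s$ with $s\geq 2$ can have a minimal first syzygy whose degree exceeds $2s$ by a superpolynomial amount. The proof combines Theorem~\ref{machine} with an idealization in the manner of Ullery \cite{Ul}.

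For an $\mm$-primary ideal $I$ whose resolution is linear for $k$ steps, that is, $\Index(I)>k$, Eisenbud, Huneke and Ulrich \cite[Conjecture~1.5 of the arXiv version]{EHU} conjectured two things: that the resolution of $I^s$ is linear for $ks$ steps, and that $I^s$ is a power of $\mm$ for $s\geq (N-1)/k$. They pointed out that it was not even known whether the powers of $I$ are linearly presented. Yang \cite{Ya1, Ya2} has recently proved the second assertion in characteristic zero. In Theorem~\ref{primary powers} we show that the first assertion is false, already for monomial ideals.

We do not claim that the bound in Theorem~\ref{main} is optimal. The general upper bound is doubly exponential in $N$ \cite{BM, CS}, and we do not know whether doubly exponential growth can occur when $\Index(I)\geq2$. Our examples are not Koszul, so the question of linear growth for Koszul algebras with linear syzygies is also left open.

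\section{Preliminaries}\label{preliminaries}

We collect here the facts on Koszul homology that we need. The field $\K$ is arbitrary throughout, and all modules are finitely generated. We write $t_i^S(M)$ when the ring has to be specified, and we put $t_i(0)=-\infty$. Recall that
\[
\reg(M)=\max_i\{t_i(M)-i\}=\max\{i+j:\ H^i_\mm(M)_j\neq0\}.
\]
For a finite sequence $\mathbf f$ of homogeneous elements, $H_i(\mathbf f;M)$ denotes Koszul homology. If $\mathbf f$ is the sequence of all the variables, then $H_i(\mathbf f;M)=\Tor^S_i(M,\K)$. Part (c) of the next lemma is the truncation principle, see \cite[Proposition~1.7 of the arXiv version]{EHU}.

\begin{lem}\label{standard}
Let $M$ be a graded $S$-module.
\begin{itemize}
\item[(a)] Let $\cdots\to G_1\to G_0\to M\to0$ be an exact sequence of graded modules. If $H_i(\mathbf f;M)$ is nonzero in some degree, then $H_{i-k}(\mathbf f;G_k)$ is nonzero in the same degree for some $0\leq k\leq i$.
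\item[(b)] Let $S'=S[z_1,\ldots,z_h]$, and let $Z$ be the vector space spanned by the $z_i$. Suppose that the $S$-module structure of $M$ extends to a graded $S'$-module structure. Then $\Tor^{S'}_i(M,\K)$ is a subquotient of
\[
\bigoplus_{b=0}^i\ \textstyle\bigwedge^bZ\otimes_\K\Tor^S_{i-b}(M,\K).
\]
\item[(c)] For every integer $d$ we have $\Tor_i(M_{\geq d},\K)_j\cong\Tor_i(M,\K)_j$ for all $j>i+d$. In particular, $t_i(M_{\geq d})\leq\max\{t_i(M),\,i+d\}$.
\end{itemize}
Statements {\rm(a)} and {\rm(b)} also hold for bigraded modules.
\end{lem}

\begin{proof}
For (a), use the spectral sequence of the tensor product of $G_\bullet$ with the Koszul complex on $\mathbf f$. For (b), filter the Koszul complex on the variables of $S'$ by the exterior degree in $Z$. For (c), the module $M/M_{\geq d}$ vanishes in degrees $\geq d$, so $\Tor_i(M/M_{\geq d},\K)_j=0$ for $j\geq i+d$. The long exact sequence of $\Tor$ gives the assertion.
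\end{proof}

Let $T$ be a standard graded polynomial ring with graded maximal ideal $\mm$, and let $e\geq1$. We write $H_i(T_e;M)$ for the Koszul homology of a graded $T$-module $M$ with respect to a basis of $T_e$. The Veronese module $M^{(e)}=\bigoplus_jM_{ej}$ is a graded module over the polynomial ring $U=\Sym(T_e)$, and
\begin{equation}\label{veronese}
\Tor_i^U(M^{(e)},\K)_j=H_i(T_e;M)_{ej},\qquad H^i_{U_+}(M^{(e)})_j=H^i_\mm(M)_{ej}.
\end{equation}
The first equality is immediate from the Koszul complex, and for the second see \cite{GW}. The following vanishing theorem is due to Green \cite{Gr}. We recall the short characteristic-free argument of Bruns, Conca and R\"omer \cite{BCR}.

\begin{lem}\label{green}
The module $H_i(T_e;T)$ vanishes in all degrees $\geq i(e+1)+e$.
\end{lem}

\begin{proof}
Let $K_i$, $Z_i$, $Y_i$ and $H_i$ be the terms, cycles, boundaries and homology of the Koszul complex. Suppose that $\reg(Z_i)\leq i(e+1)$, which is true for $i=0$. Then $H_i$ is generated in degrees $\leq i(e+1)$. Since it is annihilated by $\mm^e$, it vanishes in degrees $\geq i(e+1)+e$. The sequence $0\to Y_i\to Z_i\to H_i\to0$ now gives $\reg(Y_i)\leq i(e+1)+e$. The sequence $0\to Z_{i+1}\to K_{i+1}\to Y_i\to0$ then gives $\reg(Z_{i+1})\leq(i+1)(e+1)$, and the induction continues.
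\end{proof}

\section{Quadratic ideals with large index and large regularity}\label{regularity}

In this section we prove Theorem~\ref{main}. We first construct quadratic algebras whose first syzygies have small degrees and whose later syzygies have very large degrees. Then we turn them into domains whose first syzygies are linear.

Fix an integer $q\geq1$, and set
\[
c=2q,\qquad r=2q+2,\qquad A=\K[x_1,\ldots,x_r],\qquad \nn=(x_1,\ldots,x_r)\subset A.
\]
We work over polynomial rings $B=A[\mathbf y]$, where $\mathbf y$ is a finite, possibly empty, set of further variables. Such a ring is bigraded by $\deg x_i=(1,0)$ and $\deg y=(0,1)$ for $y\in\mathbf y$. The two components of a bidegree are called the $x$-degree and the $y$-degree. Their sum is the standard grading of $B$, and the numbers $t_i$ always refer to this grading.

Let $\mathcal C(B)$ be the category of bigraded $B$-modules which vanish in negative $x$-degrees, with bidegree-preserving maps. For $M\in\mathcal C(B)$, the part of $M$ of $x$-degree $j$ is a $\K[\mathbf y]$-module, which we denote by $M_{[j]}$.

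\begin{con}\label{functor}
Let $\varphi:B\to B$ be the $\K[\mathbf y]$-algebra homomorphism with $\varphi(x_i)=x_i^2$ for all $i$. It makes $B$ a free module over itself, so the base change
\[
\varphi^*M=B\otimes_\varphi M
\]
is an exact functor. If $f$ has bidegree $(a,b)$ and $m$ has bidegree $(j,u)$, we give $f\otimes m$ the bidegree $(a+2j,b+u)$. Thus $\varphi^*(B(-j,-u))=B(-2j,-u)$.

Let $\Phi(M)$ be the submodule of $\varphi^*M$ in $x$-degrees $\geq c$, with the $x$-degree lowered by $c$. In other words,
\[
\Phi(M)_{[j]}=(\varphi^*M)_{[j+c]}\quad\text{for } j\geq0,\qquad \Phi(M)_{[j]}=0\quad\text{for } j<0.
\]
Now take a new variable $z_\alpha$ of bidegree $(0,1)$ for each monomial $x^\alpha\in A$ of degree $c$, and put $B'=B[\mathbf z]$. Define the $B$-module
\[
\Psi(M)=\bigl(A\otimes_\K M_{[0]}\bigr)\ \oplus\ \Phi(M)(0,-1).
\]
We let $z_\alpha$ act as zero on the second summand. On the first summand we put
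\[
z_\alpha\cdot(f\otimes m)=x^\alpha f\otimes m\ \in\ \Phi(M)(0,-1)\qquad(f\in A,\ m\in M_{[0]}).
\]
These maps are $B$-linear of bidegree $(0,1)$, and the composite of any two of them is zero. Hence $\Psi(M)$ is a bigraded $B'$-module. The action is natural in $M$, and both summands are exact functors of $M$. Therefore
\[
\Psi:\mathcal C(B)\longrightarrow\mathcal C(B')
\]
is an exact functor.
\end{con}

We first examine the effect of $\Psi$ on free modules generated in small $x$-degree.

\begin{lem}\label{free}
Let $0\leq j\leq q$, let $u$ be an integer, and let $M=\Psi(B(-j,-u))$. If $\Tor_k^{B'}(M,\K)$ is nonzero in bidegree $(j',u')$, then
\[
j'\leq k\qquad\text{and}\qquad j'+u'\leq j+u+2k.
\]
\end{lem}

\begin{proof}
Since $2j\leq c$, the second summand of $M$ is
\[
\Phi(B(-j,-u))(0,-1)=(\nn^{c-2j}B)(c-2j,\,-u-1).
\]
This module is generated in bidegree $(0,u+1)$. The powers of $\nn$ have linear resolutions, so its $a$-th module $\Tor_a^B(-,\K)$ is concentrated in bidegree $(a,u+1)$. The first summand of $M$ is zero if $j>0$, and it is $B(0,-u)$ if $j=0$.

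By Lemma~\ref{standard}(b), the bidegree $(j',u')$ is either $(a,u+1+b)$ with $a,b\geq0$ and $a+b=k$, or $(0,u+k)$. In both cases $j'\leq k$ and $j'+u'\leq u+1+k$. This proves the lemma unless $j=k=0$.

Suppose that $j=k=0$. The elements $z_\alpha\cdot(1\otimes1)=x^\alpha$ generate the second summand of $M$ over $B$. Hence $M$ is generated over $B'$ by $1\otimes 1$, and $(j',u')=(0,u)$.
\end{proof}

Let us call a module $M\in\mathcal C(B)$ \emph{controlled} if, for every $i\leq q$, each bidegree $(j,u)$ in which $\Tor_i^B(M,\K)$ is nonzero satisfies
\[
j\leq i\qquad\text{and}\qquad j+u\leq 2i.
\]
The point of the next result is that these bounds are preserved without any loss, so that $\Psi$ can be applied arbitrarily often.

\begin{prop}\label{controlled}
If $M$ is controlled, then so is $\Psi(M)$.
\end{prop}

\begin{proof}
Let $G_\bullet$ be the minimal bigraded free resolution of $M$. Its terms belong to $\mathcal C(B)$, so $\Psi(G_\bullet)\to\Psi(M)\to0$ is exact. Suppose that $i\leq q$ and that $\Tor^{B'}_i(\Psi(M),\K)$ is nonzero in bidegree $(j',u')$. By Lemma~\ref{standard}(a), there are $k\leq i$ and a summand $B(-j,-u)$ of $G_k$ such that $\Tor_{i-k}^{B'}(\Psi(B(-j,-u)),\K)$ is nonzero in bidegree $(j',u')$. As $M$ is controlled, we have $0\leq j\leq k\leq q$ and $j+u\leq2k$. Lemma~\ref{free} now gives $j'\leq i-k\leq i$ and
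\[
j'+u'\leq j+u+2(i-k)\leq 2i.\qedhere
\]
\end{proof}

Set $B_0=C_0=A$, and define recursively
\[
B_{n+1}=B_n',\qquad C_{n+1}=\Psi(C_n)\in\mathcal C(B_{n+1}).
\]
At each step the variables added earlier are counted among the variables $\mathbf y$. It follows by induction that the $y$-degrees of $C_n$ lie between $0$ and $n$, and that its component of $y$-degree $0$ is $A$. In particular $C_n$ is a finitely generated $A$-module, and as such it is the direct sum of its components of fixed $y$-degree.

Let $L_n$ be the component of $C_n$ of $y$-degree $n$, graded by the $x$-degree. The first summand of $\Psi(C_n)$ has $y$-degrees at most $n$. Hence $L_0=A$ and $L_{n+1}=\Phi(L_n)$, where now $\Phi$ is taken over $A$. This component is responsible for the large syzygies.

\begin{lem}\label{large}
For every $n\geq1$ there is an integer $D_n\geq2^{n-1}-2$ such that
\[
H^1_\nn(L_n)_{D_n}\neq0\qquad\text{and}\qquad\Tor^A_{r-1}(L_n,\K)_{D_n+r}\neq0.
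\]
\end{lem}

\begin{proof}
For a monomial ideal $Q\subset A$, let $Q^{[2]}$ be the ideal generated by the squares of the monomials in $Q$. By flatness, $\varphi^*Q=Q^{[2]}$. Put $\delta_n=c(2^n-1)$, so that $\delta_{n+1}=2\delta_n+c$, and define
\[
Q_0=A,\qquad Q_{n+1}=\nn^c\,Q_n^{[2]}.
\]
The ideal $Q_n$ is generated in the single degree $\delta_n$, and it is $\nn$-primary for $n\geq1$. Since $Q_{n+1}$ is the part of $Q_n^{[2]}$ in degrees $\geq\delta_{n+1}$, induction gives $L_n=Q_n(\delta_n)$.

Define monomials by $\mu_1=x_1^{c-1}$ and $\mu_{n+1}=x_1\cdots x_r\,\mu_n^2$. We have $\mu_1\notin Q_1=\nn^c$. If the square of a monomial divides $\mu_{n+1}$, then that monomial divides $\mu_n$. Hence $\mu_n\notin Q_n$ for all $n\geq1$. Let $\varepsilon_n=\deg\mu_n-\delta_n$. Then $\varepsilon_1=-1$ and
\[
\varepsilon_{n+1}=2\varepsilon_n+r-c=2\varepsilon_n+2,
\]
so $\varepsilon_n=2^{n-1}-2$.

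Let $D_n$ be the largest degree in which the finite length module $(A/Q_n)(\delta_n)$ is nonzero. Then $D_n\geq\varepsilon_n$. This module is $H^1_\nn(L_n)$. Moreover, $\Tor_{r-1}^A(Q_n,\K)\cong\Tor_r^A(A/Q_n,\K)$ is the socle of $A/Q_n$ with degrees raised by $r$. Both assertions follow.
\end{proof}

We can now state the result on which the rest of the section depends.

\begin{thm}\label{machine}
Let $q,n\geq1$. The polynomial ring $B_n$ has $2q+2+n\binom{4q+1}{2q}$ variables, and $C_n\cong B_n/J_n$ for an ideal $J_n$ generated by quadrics. Furthermore:
\begin{itemize}
\item[(a)] $t_i(C_n)\leq2i$ for all $i\leq q$;
\item[(b)] $t_{2q+1}(C_n)\geq2^{n-1}+2q$;
\item[(c)] $H^1_\mm(C_n)_D\neq0$ for some $D\geq2^{n-1}-1$, where $\mm$ is the graded maximal ideal of $B_n$.
\end{itemize}
\end{thm}

\begin{proof}
Each step adds $\dim_\K A_c=\binom{4q+1}{2q}$ variables. The module $C_0=A$ is controlled, so $C_n$ is controlled by Proposition~\ref{controlled}. This proves (a).

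In particular, $C_n$ is generated by its part of total degree $0$, which is $\K$. Thus $C_n\cong B_n/J_n$, where $J_n$ is generated in degrees $\leq2$. The part of $C_n$ of bidegree $(1,0)$ is $A_1$. The part of bidegree $(0,1)$ is enlarged at each step by $\Phi(A)_{[0]}=A_c$. So $C_n$ and $B_n$ have the same dimension in degree $1$, and $J_n$ contains no linear forms.

Since $L_n$ is a direct summand of the $A$-module $C_n$, Lemma~\ref{large} shows that $H_{r-1}(x_1,\ldots,x_r;C_n)$ is nonzero in $x$-degree $D_n+r$. If $G_\bullet$ is the minimal bigraded free resolution of $C_n$ over $B_n$, this Koszul homology module is a subquotient of $G_{r-1}/\nn G_{r-1}$. Hence $G_{r-1}$ has a generator of $x$-degree $D_n+r\geq2^{n-1}+2q$. Its $y$-degree is nonnegative and $r-1=2q+1$, so (b) follows.

Finally, the variables $\mathbf y$ act nilpotently on $C_n$. Therefore $H^1_\mm(C_n)=H^1_\nn(C_n)$, and this has $H^1_\nn(L_n)$ as its component of $y$-degree $n$. By Lemma~\ref{large} we may take $D=D_n+n$ in (c).
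\end{proof}

The algebras $C_n$ are not reduced, and their first syzygies have bounded degree without being linear. We remove both defects by taking a Veronese subring of an analogue of the Rees-like algebra of \cite{MP}.

\begin{proof}[Proof of Theorem~\ref{main}]
Set $q=p+1$ and $e=p+3$, and let $n\geq1$. Let $T=B_n[v]$, where $v$ is one more variable, and give $T$ the standard grading. Let $\mm$ be its graded maximal ideal, and put $J=J_nT$. The ring $T[w]/(w^2-x_1x_2)$ is a standard graded domain. It contains the graded subring
\[
\widetilde R=T\oplus wJ,
\]
which is isomorphic to $T\oplus J(-1)$ as a $T$-module. Let $R=\widetilde R^{(e)}$, so that
\[
R_j=T_{ej}\oplus wJ_{ej-1}.
\]
Since $J$ is generated by quadrics and $e-1\geq2$, we have $J_{ej-1}=J_{e-1}T_{e(j-1)}$ for $j\geq1$. Hence the domain $R$ is generated by $R_1$. Write $R=S/P$ with $S=\Sym(R_1)$. Then $P$ is a prime ideal which contains no linear forms. Note that $S$ is a polynomial extension of $U=\Sym(T_e)$, and that $R$ is a finitely generated $U$-module.

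\medskip
\emph{The index.} Let $G_\bullet$ be the minimal free resolution of the $T$-module $\widetilde R$. By Theorem~\ref{machine}(a), we have $t_k(J)\leq2k+2$ for $k\leq p$. So for $k\leq p$ the module $G_k$ is a sum of modules $T(-a)$ with $a\leq2k+3$.

Let $0\leq k\leq i\leq p$ and $j\geq i+2$, and let $a\leq 2k+3$. Since $e\geq i+3$, we have
\[
ej-(i-k+1)e\ \geq\ (k+1)e\ \geq\ i+k+3\ \geq\ a+i-k.
\]
This says that $ej-a\geq(i-k)(e+1)+e$. By Lemma~\ref{green}, it follows that $H_{i-k}(T_e;G_k)_{ej}=0$. Lemma~\ref{standard}(a) then gives $H_i(T_e;\widetilde R)_{ej}=0$. In view of \eqref{veronese}, we have shown that $t_i^U(R)\leq i+1$ for all $i\leq p$. By Lemma~\ref{standard}(b),
\[
t_i^S(R)\leq\max_{0\leq b\leq i}\{b+t^U_{i-b}(R)\}\leq i+1\qquad\text{for all } i\leq p.
\]
Thus $P$ is generated by quadrics and $\Index(P)\geq p$.

\medskip
\emph{The regularity.} Let $D\geq2^{n-1}-1$ be as in Theorem~\ref{machine}(c). We have $T/J=C_n\otimes_\K\K[v]$, and $H^1_{(v)}(\K[v])$ is nonzero in every negative degree. By the K\"unneth formula for local cohomology, $H^2_\mm(T/J)$ is nonzero in every degree $\leq D-1$. As $T$ has more than three variables, $H^3_\mm(J)\cong H^2_\mm(T/J)$. Hence $H^3_\mm(\widetilde R)$ is nonzero in every degree $\leq D$.

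Since $R$ is finite over $U$, its local cohomology over $S$ is the same as over $U$. So \eqref{veronese} shows that $H^3_{S_+}(R)$ is nonzero in degree $\lfloor D/e\rfloor$. Consequently
\[
\reg(P)>\reg(R)\geq\lfloor D/e\rfloor+3\geq 2^{n-1}/e.
\]

\medskip
\emph{The number of variables.} The ring $T$ has at most $\lambda n$ variables, where $\lambda$ depends only on $p$. Hence $S$ has $\dim_\K R_1\leq2(\lambda n)^e$ variables. Given a large integer $N$, take the largest $n$ with $2(\lambda n)^e\leq N$, and adjoin variables to $S$ until there are exactly $N$. The extension of $P$ is prime and has the same Betti numbers as $P$. Since $n>(N/2)^{1/e}/\lambda-1$, its regularity is at least $2^{\gamma N^{1/e}}$ for a suitable $\gamma>0$ depending only on $p$.
\end{proof}

\begin{rem}
A Koszul algebra satisfies $t_i\leq2i$ for all $i$, see \cite{ACI}. Its regularity is therefore at most the number of variables. So for large $n$ neither $C_n$ nor the domain $R$ above is Koszul.
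\end{rem}

\section{Powers of ideals with large index}\label{powers}

We turn to the behaviour of the index under taking powers. As recalled in the introduction, for an edge ideal $I$ the condition $\Index(I)\geq2$ passes to all powers, and it forces $\reg(I^s)=2s$ for large $s$. The algebras of Section~\ref{regularity} show that for quadratic ideals in general both conclusions can fail by a wide margin.

\begin{thm}\label{quadratic powers}
Let $p\geq2$. There is a constant $\gamma>0$, depending only on $p$, such that for every sufficiently large $N$ there is an ideal $I\subset\K[x_1,\ldots,x_N]$ generated by quadrics with $\Index(I)\geq p$ and
\[
t_1(I^s)\geq2s+2^{\gamma N^{1/p}}\qquad\text{for all } s\geq2.
\]
In particular, $\Index(I^s)=1$ for all $s\geq2$.
\end{thm}

\begin{proof}
We use the notation of Section~\ref{regularity} with $q=p$ and $n\geq p+2$, and we write $B=B_n$. Let $K_\bullet$ be the Koszul complex on $x_1,\ldots,x_r$ over $B$, and put $k=r-3$. Consider the graded $B$-modules
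\[
M_1=(C_n)_{\geq p}(p),\qquad M_2=\operatorname{coker}(K_{k+1}\to K_k)(k),\qquad M_3=B/(x_1),
\]
where the truncation and the shifts refer to the total degree. They are all generated in degree $0$. The modules $M_2$ and $M_3$ have linear resolutions. By Theorem~\ref{machine}(a) and Lemma~\ref{standard}(c), we have $t_i(M_1)\leq i$ for $i\leq p$.

Write $M_j=F_j/E_j$ with $F_j$ a minimal free cover of $M_j$. Let $M$, $F$ and $E$ be the direct sums of the $M_j$, the $F_j$ and the $E_j$, respectively. Let $S=\Sym_B(F)=B[\mathbf w]$, where the basis $\mathbf w$ of $F$ is given degree $1$, and define
\[
I=(\mathbf w)^2+ES.
\]
This ideal is generated by quadrics. There is an exact sequence of $S$-modules
\[
0\to M(-1)\to S/I\to B\to0.
\]
By Lemma~\ref{standard}(b), it gives $t_i^S(S/I)\leq i+1$ for $i\leq p$. Hence $\Index(I)\geq p$.

Let $s\geq2$. The ideal $I^s$ is homogeneous with respect to the degree in $\mathbf w$. It vanishes in $\mathbf w$-degrees less than $s$, and its component of $\mathbf w$-degree $s$ is the submodule $E^s$ of $\Sym^s_B(F)$. The Koszul complex therefore shows that the part of $\Tor_1^S(I^s,\K)$ of $\mathbf w$-degree $s$ is $\Tor_1^B(E^s,\K)$. Grading by the three blocks of variables in $\mathbf w$, we see that $E_1E_2E_3^{s-2}$ is a direct summand of $E^s$. The module $E_3$ is generated by a single quadric of $S$. Hence
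\begin{equation}\label{product}
t_1^S(I^s)\geq t_1^B(E_1E_2)+2+2(s-2).
\end{equation}
Here $E_1E_2$ is the image of $E_1\otimes_BE_2$ in $F_1\otimes_BF_2$, and the latter is generated in degree $0$.

The map $E_1\otimes F_2\to F_1\otimes F_2$ is injective. So the kernel $\Theta$ of $E_1\otimes E_2\to E_1E_2$ is
\[
\Theta\cong\Tor_1^B(E_1,M_2)\cong\Tor_2^B(M_1,M_2)\cong H(p+k),
\]
where $H=H_{r-1}(x_1,\ldots,x_r;(C_n)_{\geq p})$. The module $H$ is bigraded. Since $n\geq p$, the $A$-module $(C_n)_{\geq p}$ still has $L_n$ as a direct summand. By Lemma~\ref{large}, $H$ is nonzero in $x$-degree $D_n+r$. As $H$ is annihilated by $x_1,\ldots,x_r$, it has a minimal generator of this $x$-degree, and hence one of total degree at least $D_n+r$. Therefore
\[
t_0(\Theta)\geq D_n+r-p-k\geq2^{n-1}+1-p>2.
\]
Now $E_1\otimes E_2$ is generated in degree $2$. So the exact sequence
\[
\Tor_1^B(E_1E_2,\K)\to\Theta\otimes\K\to E_1\otimes E_2\otimes\K
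\]
gives $t_1^B(E_1E_2)\geq t_0(\Theta)$. Together with \eqref{product}, this yields
\[
t_1^S(I^s)\geq2s+2^{n-1}-p-1.
\]

If $B$ has $m$ variables, then $S$ has at most $m+m^p+2^r+1$ variables. This is $O(n^p)$ for fixed $p$. We conclude by choosing $n$ and adjoining variables, as in the proof of Theorem~\ref{main}.
\end{proof}

The ideals just constructed are far from being $\mm$-primary. Sturmfels \cite{St} and Conca \cite{Co} gave monomial ideals with a linear resolution whose powers do not all have one, and those ideals are not $\mm$-primary either. It was conjectured in \cite{EHU} that in the $\mm$-primary case the number of linear steps of $I^s$ is at least $s$ times that of $I$. Our last result disproves this. Its proof is independent of Section~\ref{regularity}.

\begin{thm}\label{primary powers}
Let $p\geq2$ and $\ell\geq2$. There is an $\mm$-primary monomial ideal $I$, generated in a single degree, such that $\Index(I)\geq p$ and $\Index(I^s)=1$ for all $2\leq s\leq\ell$.
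\end{thm}

\begin{proof}
Choose an integer $k$ with $2k\geq\ell(p-1)+2$. Note that $k\geq p$. Take variables $a,b,y_1,\ldots,y_\ell$. In further, pairwise disjoint, sets of variables take squarefree monomials $X_1,Z_1,X_2,Z_2$ of degree $k$ and $W_3,\ldots,W_\ell$ of degree $k+1$. Let $S$ be the polynomial ring in all these variables.

Let $J_0$ be the ideal generated by the squares of all the variables, the products $y_iy_j$ with $i\neq j$, and the monomials $y_1ab$ and $y_2ab$. Let $J$ be generated by $J_0$ and the following monomials of degree $k+2$:
\begin{equation}\label{big}
y_1aX_1,\quad y_1bZ_1,\quad y_2bX_2,\quad y_2aZ_2,\quad y_jW_j\ \ (3\leq j\leq\ell).
\end{equation}
Set $d=k+p+1$ and $I=J_{\geq d}$. Then $I$ is $\mm$-primary and generated in degree $d$.

\medskip
\emph{The index of $I$.} The Taylor resolution gives $t_i(S/J_0)\leq3i$. Add the monomials \eqref{big} to $J_0$ one at a time. Let $g$ be one of them, let $y_j$ be the variable among $y_1,\ldots,y_\ell$ that divides it, and let $J'$ be the ideal generated by $J_0$ and the monomials added before $g$.

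The ideal $J':g$ contains the variables dividing $g$, all $y_i$ with $i\neq j$, and the squares of all variables. If $j\leq2$, it also contains the one of $a,b$ that does not divide $g$. Every generator of $J'$ other than a square is divisible by some $y_i$ with $i\neq j$ or, when $j\leq 2$, by that one of $a,b$. Hence the listed elements generate $J':g$. So $J':g$ is a complete intersection generated in degrees $\leq2$, and $t_i(S/(J':g))\leq 2i$. From the exact sequence
\[
0\to\bigl(S/(J':g)\bigr)(-k-2)\to S/J'\to S/(J'+(g))\to0
\]
we obtain by induction that $t_i(S/J)\leq\max\{3i,k+2i\}$ for all $i$. For $i\leq p-1$ we have $i+1\leq k$, and therefore
\[
t_i(J)\leq k+2(i+1)\leq d+i.
\]
By Lemma~\ref{standard}(c), $\Index(I)\geq p$.

\medskip
\emph{The index of the powers.} Let $2\leq s\leq\ell$, and consider the squarefree monomial
\[
\mu=ab\,y_1\cdots y_s\,X_1Z_1X_2Z_2\,W_3\cdots W_s.
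\]
Suppose that a product of $s$ of the given generators of $J$ divides $\mu$. The factors are then squarefree and pairwise coprime. Every squarefree generator is divisible by some $y_j$, so each factor contains exactly one of $y_1,\ldots,y_s$. For $j\geq3$, the factor containing $y_j$ is $y_jW_j$. The factors containing $y_1$ and $y_2$ are each divisible by $a$ or by $b$, and they are coprime. This leaves exactly two products:
\[
(y_1aX_1)(y_2bX_2)\prod_{j=3}^sy_jW_j\qquad\text{and}\qquad(y_1bZ_1)(y_2aZ_2)\prod_{j=3}^sy_jW_j.
\]
Neither divides the other, and their least common multiple is $\mu$. The part of $\Tor_1(J^s,\K)$ of multidegree $\mu$ depends only on the monomials of $J^s$ that divide $\mu$. It is therefore the same as for the ideal generated by these two products, and so it is nonzero.

Since $J$ is generated in degrees $\leq d$, we have $I^s=(J^s)_{\geq sd}$. By the choice of $k$,
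\[
\deg\mu=s(k+2)+2k\ \geq\ s(k+2)+s(p-1)+2=sd+2.
\]
Lemma~\ref{standard}(c) now shows that $I^s$ has a minimal first syzygy of degree $\deg\mu>sd+1$. Hence $\Index(I^s)=1$.
\end{proof}

\begin{rem}
For $p=\ell=k=2$, the proof gives a linearly presented $\mm$-primary ideal generated by monomials of degree $5$ in $12$ variables. Its square has a minimal first syzygy of degree $12$.
\end{rem}

\end{document}
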